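\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{oq}{Open Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\polyL}{\mathsf{polyL}}
\newcommand{\SPACE}{\mathsf{SPACE}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}

\title{Can large edge weights force sequential computation?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{aspect ratio} $W$ of a weighted graph is its largest edge weight divided by its smallest. Many parallel algorithms slow down as $W$ grows, and one would like to remove this dependence. We ask whether this is possible for weighted matroid intersection, the classical generalization of shortest paths and bipartite matching. Our instances are fully explicit: bipartite graphs of logarithmic degree, with a matroid listed at each vertex. We show:
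\begin{itemize}
\item Weighted matroid intersection is $\PP$-hard under polylogarithmic-space reductions. So it is not in $\NC$ unless all of $\PP$ can be decided in polylogarithmic space.
\item For the associated stable matching problem, the aspect ratio is the cause of the hardness. The problem can be solved in parallel time $\polylog(n)\cdot\log (2W)$, and a factor $(\log W)^{\Omega(1)}$ is necessary unless $\PP\subseteq\SPACE(n^\delta)$ for every $\delta>0$.
\item Every instance of that problem has a valid reweighting of aspect ratio at most $3$. Yet finding one of even quasi-polynomial aspect ratio is as hard as simulating all of $\PP$ in polylogarithmic space.
\end{itemize}
The obstacle to such results is that matching gadgets cannot copy a bit, so signals fade geometrically during a computation. We reverse this fading by combining a decoder built from split matroids with a random-walk scheme that recycles used wires. The case of ordinary matchings remains open.
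\end{abstract}

\section{Introduction}

Algorithms for weighted graphs are often designed for small weights first, and then extended by treating one weight scale at a time. The price is a factor of $\log W$ or worse, where
\[
W=\frac{\max_e w(e)}{\min_e w(e)}
\]
is the \emph{aspect ratio}. Bernstein, Bodwin, and Wein \cite{BBW} asked whether this price can be avoided once and for all, by reweighting the input so that $W=\poly(n)$. They showed that no such reweighting can preserve all shortest paths in general. Wang and Wein \cite{WW} proved the same for integer reweightings of DAGs.

These theorems rule out one method of removing large weights. They leave open the question behind it, which is whether large weights make a problem harder. That question is sharpest in parallel computation. Weights written in binary allow $\log W$ to be polynomial in the input size, and then a factor $\log W$ separates a fast parallel algorithm from a sequential one.

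\paragraph{Main Questions (Informal):}
\begin{itemize}
\item \emph{Can large edge weights make a problem of shortest-path type inherently sequential?}
\item \emph{When a good reweighting does exist, can it be found in parallel?}
\end{itemize}

There is a classical ladder of such problems: shortest paths, bipartite matching, and matroid intersection. Each is a special case of the next, and the last two are solved by repeated shortest path computations. Here is what is known.
\begin{itemize}
\item \textbf{Shortest paths} are in $\NC$ for arbitrary weights, by repeated squaring.
\item \textbf{Matching} is in randomized $\NC$ for polynomially bounded integer weights \cite{KUW,MVV}. With binary weights it is hard for the comparator circuit class $\mathsf{CC}$. Whether it is $\PP$-hard is a long-standing open problem \cite{GHR,CFL}.
\item \textbf{Matroid intersection} is in randomized $\NC$ for linear matroids with small weights \cite{NSV}. For general matroids there is a polynomial lower bound on rounds of oracle queries \cite{CCK}. That bound relies on hiding the matroids, and says nothing about instances that are written down.
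\end{itemize}

We prove hardness on the third rung, for explicit instances of the following form.

\begin{definition}[Matroid graph]
A \emph{matroid graph} is a bipartite graph with positive integer edge weights $w$, written in binary, in which every vertex has a matroid on its incident edges, given by the list of its bases. A \emph{matching} is an edge set $M$ that is independent at every vertex. It is \emph{stable} if every edge $e\notin M$ has an endpoint at which $e$ is spanned by the edges of $M$ of weight at least $w(e)/2$.
\end{definition}

We write $n$ for the input length and $\Delta$ for the maximum degree. If all the matroids are uniform of rank one, these are ordinary matchings. In general they are the common independent sets of two matroids, one for each side of the graph. A maximum-weight matching can therefore be found in polynomial time \cite{Frank}. Stability relaxes Fleiner's notion of a matroid kernel \cite{Fleiner} by ignoring factors of two. A stable matching always exists: scan the edges from heaviest to lightest and keep each one that fits. We call the result the \emph{greedy} matching.

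\paragraph{Main Questions (Formal):}
\begin{itemize}
\item \emph{Can a maximum-weight matching, or a stable one, be found in parallel time $\polylog(n)$ regardless of $W$?}
\item \emph{Can we compute, in parallel, new weights of small aspect ratio whose stable matchings are stable for the old weights?}
\end{itemize}

Throughout, parallel algorithms use $\poly(n)$ processors. Parallel time $t$ can then be simulated in space $\poly(t,\log n)$. We write $\polyL$ for polylogarithmic space.

\subsection{Hardness of Weighted Matroid Intersection}

Our main theorem says that large weights can carry out an arbitrary computation.

\begin{theorem}[Main theorem]\label{thm:main}
There is an algorithm, using space $\polylog(T)$, that takes a Boolean circuit with $T$ gates together with its input, and outputs a matroid graph $G$ and an edge $e^*$ such that:
\begin{enumerate}
\item $n\le 2^{O(\log^2T\log\log T)}$, $\Delta=O(\log n)$, and $\log W\le T^{O(1)}$;
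\item $G$ has exactly one stable matching, which is also its unique maximum-weight matching;
\item this matching contains $e^*$ if and only if the circuit outputs $1$.
\end{enumerate}
Hence neither maximum-weight nor stable matchings can be found in polylogarithmic space, and in particular not in $\NC$, unless $\PP\subseteq\polyL$.
\end{theorem}

Matroids of constant size already give a weaker form of hardness.

\begin{theorem}[Hardness for bounded degree]\label{thm:const}
Suppose there is a constant $c$ such that, for every fixed $\Delta$, maximum-weight (or stable) matchings in matroid graphs of degree $\Delta$ can be found in space $O(\log^c n)$. Then $\PP\subseteq\SPACE(n^\delta)$ for every $\delta>0$.
\end{theorem}

Either collapse would go far beyond Williams's simulation of time $t$ in space about $\sqrt t$ \cite{Williams}.

\subsection{The Role of the Aspect Ratio}

For stable matchings we can attribute the hardness to the weights. The usual bucketing method gives an upper bound.

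\begin{theorem}[Upper bound for small aspect ratio]\label{thm:ub}
A stable matching can be found in parallel time $\Delta^2\cdot\log(2W)\cdot\polylog(n)$.
\end{theorem}

So for logarithmic degree and quasi-polynomial aspect ratio, the problem is in $\NC$. The dependence on $\log W$ is necessary up to its exponent.

\begin{theorem}[Lower bound in terms of aspect ratio]\label{thm:logW}
Unless $\PP\subseteq\SPACE(n^\delta)$ for every $\delta>0$, there is an $\varepsilon>0$ such that stable matchings cannot be found in parallel time $\polylog(n)\cdot(\log 2W)^{\varepsilon}$, even when $\Delta=O(\log n)$.
\end{theorem}

This answers the second main question. Call a reweighting $H$ of $G$ a \emph{preserver} if every stable matching of $H$ is stable in $G$. For shortest paths, the barrier found in \cite{BBW} is that good preservers do not exist. Here they always exist, and the barrier is computational.

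\begin{corollary}[Reweighting is hard]\label{cor:rew}
Every matroid graph has a preserver of aspect ratio at most $3$. Unless $\PP\subseteq\polyL$, no polylogarithmic-space algorithm finds a preserver of aspect ratio $2^{\polylog(n)}$.
\end{corollary}

\subsection{Discussion: Computing Without Fan-Out}

Large \emph{capacities} have long been known to make maximum flow $\PP$-complete \cite{GSS}. There, one edge can carry exponentially many units of flow, which can be split among the later gates of a circuit. Large \emph{weights} offer no such resource. Deleting one vertex changes an optimal or greedy matching along a single alternating path, so a gadget cannot copy a bit. This difficulty led to the study of comparator circuits and other circuits with restricted fan-out. Mayr and Subramanian \cite{MS} conjectured that the resulting classes are smaller than $\PP$; see \cite{CFL} for the history. Our gadgets have the same restriction. We get around it with a quasi-polynomial number of wires.

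Several ingredients are borrowed. Our matroids are elementary split matroids \cite{JS,BKSYY}. Reading several symbols of a Reed--Muller codeword from one curve is a standard tool from probabilistically checkable proofs \cite{ALMSS}. Our measure of cost, input copies per output copy, is the amortized complexity of Potechin \cite{Potechin} and Robere and Zuiddam \cite{RZ}. Computing on top of unknown content that is later returned is in the spirit of catalytic computation \cite{BCKLS}.

\subsection{Open Problems and Future Directions}

Our results fall short in three ways. First, the proof needs matroids other than uniform ones, and we do not know how to make them linear.

\begin{oq}
Does Theorem~\ref{thm:main} hold for ordinary bipartite matching, or for linear matroids?
\end{oq}

Second, our reduction has quasi-polynomial size.

\begin{oq}
Is the problem $\PP$-complete under logarithmic-space reductions?
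\end{oq}

Third, we separate small from large weights only for stable matchings. For maximum-weight matchings we prove only the hardness half.

\begin{oq}
Is maximum-weight matching in matroid graphs in $\NC$ when the weights are polynomially bounded?
\end{oq}

\subsection{Paper Organization}

Section~\ref{sec:warm} shows that weights can simulate circuits of \emph{matroid gates}. Section~\ref{sec:decode} uses these gates to perform one step of an encoded computation. Section~\ref{sec:halve} is the core of the proof: it restores the signal that such steps consume. Section~\ref{sec:lb} derives the lower bounds, and Section~\ref{sec:ub} proves Theorem~\ref{thm:ub} and Corollary~\ref{cor:rew}.

\section{Warm Up: From Matroid Circuits to Weighted Graphs}\label{sec:warm}

\begin{definition}[Matroid gate]
A \emph{gate of width $s$} is a matroid on a disjoint union $I\cup O$, where $I$ and $O$ are both bases of size $s$ and $O$ is linearly ordered. On input $X\subseteq I$, start from $X$ and scan $O$ in order, adding each element that keeps the set independent. The output is the set $Y\subseteq O$ of \emph{rejected} elements.
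\end{definition}

We view $X$ and $Y$ as strings of $s$ bits. The scan ends with a base, so $|Y|=|X|$. That is, \emph{gates preserve the number of ones}. For example, the uniform matroid of rank two on four elements rejects the last $|X|$ elements of $O$. It is a comparator.

A \emph{matroid circuit} has a fixed set of wires and a sequence of layers. Each layer applies gates to disjoint groups of wires, and the number of layers is the \emph{depth}. A circuit maps the all-zero string to itself, and likewise the all-one string. Using comparators we can sort any $r$ wires in depth $O(\log^2r)$ \cite{Batcher}. We always sort with the ones first.

\begin{lemma}\label{lem:graph}
Take a matroid circuit of depth $d$ with gates of width at most $s$, an input to it, and a wire that passes through some gate. In logarithmic space we can build a matroid graph with an edge $e^*$, such that $\Delta\le 2s$ and $\log W=O(ds\log|E|)$, where $E$ is its edge set. The graph has a unique stable matching, which is also its unique maximum-weight matching. This matching contains $e^*$ if and only if the given wire ends with value $0$.
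\end{lemma}

\subsection{Construction}

The gates cut each wire into \emph{segments}.
\begin{itemize}
\item There is a vertex for each gate and a vertex for each segment.
\item Each element of a gate is an edge, joining the gate to the corresponding incoming or outgoing segment. The gate's vertex has the gate's matroid.
\item A segment's vertex has the uniform matroid of rank one. The exception is the first segment of a wire with input $0$, which has rank zero.
\item For a gate in layer $i$, its $p$th input edge has \emph{class} $2s(i-1)+p$, and its $p$th output edge has class $2s(i-1)+s+p$. An edge of class $c$ has weight $\beta^{2sd-c}$, where $\beta$ is the least power of two exceeding $2|E|$.
\item The edge $e^*$ joins the last segment of the given wire to the gate before it.
\end{itemize}
Note that edges of the same class share no endpoint.

\subsection{Analysis}

\begin{proof}[Proof of Lemma~\ref{lem:graph}]
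Let $M^*$ be the greedy matching. We claim that, once the gate producing a segment has been scanned, the segment's vertex can accept an edge if and only if the segment has value $1$. For first segments this holds by construction. Suppose it holds for the segments entering a gate. Since $I$ is independent, greedy takes exactly the input edges with value $1$. The outgoing segments are still free, so greedy then treats the output edges exactly as in the definition of a gate. An outgoing segment stays free if and only if its edge is rejected. This proves the claim, and with it the statement about $e^*$.

Now let $M\ne M^*$ be a matching, and consider the first class in which they differ. The edges of this class are vertex-disjoint. So $M^*$ contains every one of them that can be added to the common part in the earlier classes. Hence, within this class, $M$ is a proper subset of $M^*$. Choose $e\in M^*\setminus M$ in the class.

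All later edges together weigh less than $e$, so $w(M)<w(M^*)$. Also, every edge of $M$ that touches $e$ and has weight at least $w(e)/2$ lies in an earlier class, and hence in $M^*$. These edges cannot span $e$ at either endpoint, because $M^*$ is a matching. So $M$ is not stable.
\end{proof}

It remains to simulate Boolean circuits by matroid circuits.

\section{Decoding with Matroids}\label{sec:decode}

\paragraph{High-Level Approach:} Flipping one input of a matroid circuit flips only one output. But if the legal inputs of a gate are far apart, then a constant fraction of its outputs may depend on the input in an arbitrary way. We first build such gates. We then apply them to a locally decodable code. As a result, any function of $k$ code symbols costs $16$ wires per copy. The point is that this cost does not depend on $k$.

\subsection{The Decoder Gate}

For sets of equal size, write $d(A,B)=|A\setminus B|$. The next lemma describes a special case of the matroids in \cite{BKSYY}. We include the short proof.

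\begin{lemma}\label{lem:split}
Let $t\ge1$, and let $\mathcal H$ be a family of $s$-subsets of a finite set with pairwise distances at least $2t$. The $s$-subsets at distance at least $t$ from every member of $\mathcal H$, if there are any, are the bases of a matroid.
\end{lemma}

\begin{proof}
Let $B,B'$ be such sets and let $e\in B\setminus B'$. We need $e'\in B'\setminus B$ such that $B-e+e'$ is again such a set. Call $H\in\mathcal H$ \emph{critical} if $e\notin H$ and $d(B,H)=t$. If $H$ is not critical then $|(B-e)\setminus H|\ge t$, so $H$ places no restriction on $e'$. Two distinct critical sets would satisfy
\[
d(H,H')\le |H\setminus B|+|(B-e)\setminus H'|=2t-1,
\]
so there is at most one. If $H$ is critical, then $|B'\setminus H|\ge t>|(B-e)\setminus H|$. Hence some $e'\in B'\setminus B$ lies outside $H$, and for this choice $d(B-e+e',H)=t$.
\end{proof}

\begin{lemma}[Decoder]\label{lem:decoder}
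Let $|I|=s$ be even and let $1\le t\le s/2$. Let $\mathcal S$ be a family of $(s/2)$-subsets of $I$ with pairwise distances at least $2t$, and let $g:\mathcal S\to\{0,1\}$. There is a gate of width $s$ with $t$ designated outputs that all equal $g(S)$ on every input $S\in\mathcal S$.
\end{lemma}

\begin{proof}
Divide $O$ into consecutive blocks $Z,A,A',Z'$ of sizes $s/2-t$, $t$, $t$, and $s/2-t$. The designated outputs are those of $A$. For $S\in\mathcal S$ put
\[
H_S=\begin{cases}S\cup Z\cup A&\text{if }g(S)=1,\\ S\cup Z\cup A'&\text{if }g(S)=0,\end{cases}
\]
and let $B_S$ be the other of these two sets. The sets $H_S$ have size $s$ and pairwise distances at least $2t$. Apply Lemma~\ref{lem:split} to them. Both $I$ and $O$ are at distance $s/2$ from every $H_S$, so they are bases. Each $B_S$ is also a base, since it is at distance $t$ from $H_S$ and at least $2t$ from every other $H_{S'}$.

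Run the gate on $S$. If $g(S)=0$, then $S\cup Z\cup A=B_S$ is independent, so no element of $A$ is rejected. If $g(S)=1$, the scan first accepts $Z$, because $S\cup Z\subseteq B_S$. It now holds $s-t$ elements of $H_S$, and no base contains more. So every element of $A$ is rejected.
\end{proof}

\subsection{The Code}

Fix the absolute constants
\[
R=2^9,\qquad k=R^2/2,\qquad L_0=R^2.
\]
A \emph{state} is a string $\sigma\in\{0,1\}^T$. Let $m\ge D\ge1$ be integers with $\binom mD\ge T$, to be chosen later. Let $q$ be the least power of two with $q\ge4kD$. Let $\F$ be the field with $q$ elements, with trace map $\Tr:\F\to\F_2$.

Choose distinct $D$-subsets $J_1,\dots,J_T$ of $\{1,\dots,m\}$, and define
\[
P_\sigma(x)=\sum_{i=1}^T\sigma_i\prod_{j\in J_i}x_j .
\]
A \emph{position} is a triple $f=(x,a,b)\in\F^m\times\F\times\F_2$. We regard it as the Boolean function
\[
f(\sigma)=\Tr(aP_\sigma(x))+b .
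\]
Let $\cP$ be the set of positions, and let $N=|\cP|=2q^{m+1}$. We will use three facts.
\begin{itemize}
\item For every $\sigma$, exactly half of the positions equal $1$. To see this, flip $b$.
\item Every position is an affine function of $\sigma$ over $\F_2$.
\item Each bit $\sigma_i$ and its negation are positions. To see this, let $x$ be the indicator vector of $J_i$ and take $\Tr(a)=1$.
\end{itemize}

\begin{lemma}\label{lem:local}
Let $g(\sigma)$ be any Boolean function of at most $k$ positions. There is a one-layer circuit on $Nq/2$ wires, with gates of width $q^2$, that for every $\sigma$ turns $q/2$ copies of each position of $\sigma$ into $Nq/32$ copies of $g(\sigma)$.
\end{lemma}

\begin{proof}
Write $g(\sigma)=g_0(P_\sigma(x^1),\dots,P_\sigma(x^k))$ for some points $x^i\in\F^m$. Choose distinct $\tau_1,\dots,\tau_k\in\F$, and a set $Q$ of $q/2$ other field elements. Let $\gamma_0:\F\to\F^m$ be the curve of degree less than $k$ with $\gamma_0(\tau_i)=x^i$. For $r\in\F^m$ put
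\[
\gamma_r(\tau)=\gamma_0(\tau)+r\prod_{i=1}^k(\tau-\tau_i).
\]

Let $I=Q\times\F\times\F_2$, so that $|I|=q^2$. For a univariate polynomial $u$ of degree at most $kD$, define
\[
S_u=\{(\tau,a,b)\in I:\Tr(au(\tau))+b=1\}.
\]
This set contains half of $I$. Distinct $u,u'$ differ at no fewer than $q/2-kD\ge q/4$ points of $Q$. At each such point the traces differ for $q/2$ values of $a$. Hence $d(S_u,S_{u'})\ge q^2/8$. Lemma~\ref{lem:decoder}, with $t=q^2/16$, gives a gate that turns $S_u$ into $t$ copies of $g_0(u(\tau_1),\dots,u(\tau_k))$.

Use one such gate for each $r\in\F^m$, and feed its input $(\tau,a,b)$ with the position $(\gamma_r(\tau),a,b)$. The gate receives $S_u$ for $u=P_\sigma\circ\gamma_r$, so its designated outputs equal $g(\sigma)$. There are $q^mt=Nq/32$ designated outputs in total. For each $\tau\in Q$, the map $r\mapsto\gamma_r(\tau)$ is a bijection of $\F^m$. So every position is used exactly $|Q|=q/2$ times.
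\end{proof}

\subsection{Machines}

\begin{definition}[Machine]
Let $\varphi$ be a map from states to states. Let $K\ge N^2q/2$ and $L\le L_0^2$ be powers of two. A \emph{machine for $\varphi$ with loss $L$} is a matroid circuit on $K$ wires with the following labels and property. Each position labels $K/N$ of the inputs and $K/(NL)$ of the outputs. For every $\sigma$, if each input labeled $f$ carries $f(\sigma)$, then each output labeled $f$ carries $f(\varphi(\sigma))$.
\end{definition}

The numbers here are integers, since $K/N\ge q^3>L_0^2$. A $1/L$ fraction of the outputs are labeled, and we call the others \emph{spent}.

\begin{lemma}[One step]\label{lem:step}
Suppose $\varphi$ adds (mod $2$) to one bit of the state a Boolean function of at most two other bits. Then $\varphi$ has a machine of depth $1$ and loss $L_0$ on $N^2q/2$ wires.
\end{lemma}

\begin{proof}
Since $f$ is affine, $f(\varphi(\sigma))$ is determined by $f(\sigma)$ and the two bits. So it is a function of three positions. Apply Lemma~\ref{lem:local} once for each $f\in\cP$. This gives loss $16$, and we erase the surplus labels.
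\end{proof}

\begin{lemma}[Composition]\label{lem:compose}
If $\varphi$ and $\psi$ have machines with $K$ wires, loss $L_0$, and depth at most $d$, then $\psi\circ\varphi$ has a machine with $L_0K$ wires, loss $L_0^2$, and depth at most $2d$.
\end{lemma}

\begin{proof}
Run $L_0$ copies of the first machine side by side. Their labeled outputs form exactly one input for the second machine.
\end{proof}

\section{Halving the Loss}\label{sec:halve}

Composition alone would give loss $2^{\Theta(T)}$ after $T$ steps. In this section we reduce the loss of an arbitrary machine, treating it as a black box.

\begin{lemma}[Halving]\label{lem:halve}
Suppose $\varphi$ has a machine $C$ with $K$ wires, depth $d$, and loss $L\ge L_0$. Then $\varphi$ has a machine with $K'=16R^3N^{k-1}K$ wires, depth at most $kd+O(\log^2K')$, and loss $L/2$.
\end{lemma}

\paragraph{High-Level Approach:} Almost all outputs of $C$ are spent, and we would like to use them again. All we know about them is how many are ones. So we arrange for this count to be the only thing that later copies of $C$ need.

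A sequence of positions defines a walk with steps $\pm1$. Our wires will record whether such a walk ends above a threshold $\ell$. Fix all but the last position, and let $y$ be the endpoint of the shorter walk. As the last position $f$ ranges over $\cP$, the wires are all ones if $y>\ell$ and all zeros if $y<\ell$. If $y=\ell$, they carry the values $f(\sigma)$, which form a legal input for $C$. We run $C$ without knowing which case holds. In every case, sorting the spent wires yields threshold wires for the shorter walk. We can therefore repeat the process about $k$ times.

Only about $\sqrt k$ thresholds matter, so in each round about a $1/\sqrt k$ fraction of the copies do useful work. Over $k$ rounds we gain a factor of order $\sqrt k$. Creating the first threshold wires costs only a factor $16$, by Lemma~\ref{lem:local}. For large constant $k$ the gain exceeds the cost.

\subsection{Construction}

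For a sequence $\pi=(f_1,\dots,f_j)\in\cP^j$, let
\[
y_\pi=\sum_{i=1}^j\bigl(2f_i(\sigma)-1\bigr).
\]
Note that $y_\pi\equiv j\pmod 2$. We write $\pi f$ for $\pi$ extended by $f$. We will assign to wires \emph{types} $(\pi,h)$, where $h\not\equiv j\pmod 2$. A wire of this type is meant to carry $1$ if and only if $y_\pi>h$. Define
\[
c_j(\ell)=\max\{2j-\ell^2,\,0\}.
\]
The new machine has three phases.

\begin{enumerate}
\item \textbf{Create.} For every $\pi\in\cP^k$ and every odd $h$ with $|h|<R$, use Lemma~\ref{lem:local} to make $R^2K/N$ wires of type $(\pi,h)$.

\item \textbf{Run and recycle.} Perform rounds $j=k-1,k-2,\dots,1$. In round $j$ there is a \emph{site} $(\pi,\ell)$ for every $\pi\in\cP^j$ and every $\ell\equiv j\pmod 2$. At this site, place $N^{k-1-j}c_j(\ell)$ copies of $C$. For each copy:
\begin{itemize}
\item Feed each input labeled $f$ with an unused wire of type $(\pi f,\ell)$.
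\item Set the labeled outputs aside.
\item Sort the spent outputs. Give the first half type $(\pi,\ell-1)$ and the second half type $(\pi,\ell+1)$.
\end{itemize}

\item \textbf{Collect.} For each $f\in\cP$, sort together all the outputs labeled $f$, over all copies and all rounds.
\end{enumerate}

In Phase 1, the number $R^2K/N$ is a multiple of $Nq/32$, so we can use whole copies of the circuit in Lemma~\ref{lem:local}. There are $R$ values of $h$. The phase therefore uses $16\cdot N^k\cdot R\cdot R^2K/N=K'$ wires, with equally many inputs for each position. The later phases add no wires. The wiring does not depend on $\sigma$.

\subsection{Analysis}

We check that we never run out of wires, that wires carry what their types say, and that Phase 3 yields enough output.

\begin{lemma}\label{lem:supply}
In every round there are enough wires of each type.
\end{lemma}

\begin{proof}
Let $\pi\in\cP^j$ with $2\le j\le k$. Wires of type $(\pi,h)$ are requested by only one site, which is in round $j-1$. It requests
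\[
N^{k-j}c_{j-1}(h)\cdot K/N
\]
of them. For $j=k$ this is at most $R^2K/N$, and it is zero unless $|h|<R$. So Phase 1 supplies enough.

For $j<k$, the wires come from the sites $(\pi,h-1)$ and $(\pi,h+1)$, which supply
\[
N^{k-1-j}\cdot\frac{c_j(h-1)+c_j(h+1)}2\cdot\Bigl(1-\frac1L\Bigr)K .
\]
We may assume $c_{j-1}(h)>0$. Put $A=2j-h^2-1=c_{j-1}(h)+1$, so that $0<A<2k\le L$. Since $c_j(\ell)\ge2j-\ell^2$, the average in the last display is at least $A$. Finally, $(1-1/L)A\ge A-1=c_{j-1}(h)$.
\end{proof}

Fix a state $\sigma$. Call a copy of $C$ at site $(\pi,\ell)$ \emph{full} if $y_\pi>\ell$, \emph{empty} if $y_\pi<\ell$, and \emph{active} if $y_\pi=\ell$.

\begin{lemma}\label{lem:types}
When a wire is given type $(\pi,h)$, it carries $1$ if and only if $y_\pi>h$. An output labeled $f$ carries $1$ in a full copy, $0$ in an empty copy, and $f(\varphi(\sigma))$ in an active copy.
\end{lemma}

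\begin{proof}
The first statement holds in Phase 1. We proceed by induction over the rounds. At site $(\pi,\ell)$, an input labeled $f$ carries $1$ if and only if $y_\pi+2f(\sigma)-1>\ell$. Recall that $y_\pi\equiv\ell\pmod2$.

In a full copy, $y_\pi\ge\ell+2$. All inputs are $1$, and hence so are all outputs. This is correct for both types $(\pi,\ell\pm1)$.

In an empty copy, $y_\pi\le\ell-2$. All inputs and outputs are $0$, which is again correct for both types.

In an active copy, each input labeled $f$ carries $f(\sigma)$. So each output labeled $f$ carries $f(\varphi(\sigma))$. Exactly half of the inputs are ones, and exactly half of the labeled outputs are ones. Since $C$ preserves the number of ones, exactly half of the spent outputs are ones. After sorting, the wires of type $(\pi,\ell-1)$ carry $1$ and those of type $(\pi,\ell+1)$ carry $0$. This is correct, because $y_\pi=\ell$.
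\end{proof}

Which copies are active depends on $\sigma$. The next lemma says that their number does not.

\begin{lemma}\label{lem:count}
The number $F$ of full copies and the number $U$ of active copies are independent of $\sigma$. Moreover, $U\ge32R^3N^{k-1}$.
\end{lemma}

\begin{proof}
For every $\sigma$, exactly half of the positions equal $1$. So for uniformly random $\pi\in\cP^j$, the value $y_\pi$ is distributed as a sum $Y_j$ of $j$ independent uniform signs. Thus
\[
F=N^{k-1}\sum_{j=1}^{k-1}\ \sum_{\ell\equiv j\ (\mathrm{mod}\ 2)}c_j(\ell)\Pr[Y_j>\ell],
\qquad
U=N^{k-1}\sum_{j=1}^{k-1}\mathbb E\,[c_j(Y_j)] .
\]
Neither expression involves $\sigma$. Also $\mathbb E[c_j(Y_j)]\ge2j-\mathbb E[Y_j^2]=j$. Therefore
\[
\frac U{N^{k-1}}\ge\frac{k(k-1)}2\ge\frac{k^2}4=\frac{R^4}{16}=32R^3.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:halve}]
Fix $f\in\cP$. By Lemma~\ref{lem:types}, the number of ones among all outputs labeled $f$ is
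\[
\bigl(F+U\cdot f(\varphi(\sigma))\bigr)\cdot\frac K{NL}.
\]
After Phase 3 sorts these wires, skip the first $FK/(NL)$. The next $UK/(NL)$ wires all carry $f(\varphi(\sigma))$. By Lemma~\ref{lem:count}, these are the same wires for every $\sigma$, and their number is at least
\[
\frac{32R^3N^{k-1}K}{NL}=\frac{K'}{N\cdot(L/2)}.
\]
Label exactly this many of them with $f$. This gives loss $L/2$. The circuit consists of one layer of decoders, $k-1$ rounds of $C$, and $k$ rounds of sorting, which gives the depth bound.
\end{proof}

\section{The Lower Bounds}\label{sec:lb}

\subsection{Construction}

We may assume that $T$ is a power of two, and that each gate of the given Boolean circuit is a constant or the NAND of two earlier gates. The last gate is the output. Evaluating such circuits is $\PP$-complete under logarithmic-space reductions \cite{GHR}.

Let $\varphi_i$ add to bit $i$ of the state the value of gate $i$, as computed from the earlier bits. Then $\varphi=\varphi_T\circ\dots\circ\varphi_1$ maps the zero state to the list of all gate values.

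Lemma~\ref{lem:step} gives a list of $T$ machines with loss $L_0$. Repeat the following $\log_2T$ times.
\begin{itemize}
\item Compose the machines in consecutive pairs, using Lemma~\ref{lem:compose}. The loss becomes $L_0^2$.
\item Apply Lemma~\ref{lem:halve} to each machine $18$ times. Since $L_0=2^{18}$, the loss returns to $L_0$.
\end{itemize}
At each stage, all machines in the list have the same number of wires. We end with one machine for $\varphi$.

Give this machine the encoding of the zero state, in which position $(x,a,b)$ has value $b$. Choose an output wire labeled with the negation of bit $T$, and apply Lemma~\ref{lem:graph}. The resulting graph satisfies items 2 and 3 of Theorem~\ref{thm:main}.

\subsection{Analysis}

Put $S=\log T\cdot\log N+q^2$.

\begin{lemma}\label{lem:size}
The graph has size $2^{O(S)}$ and degree at most $2q^2$, and $\log W\le(TS)^{O(1)}$. It can be constructed in space $S^{O(1)}$. All implied constants are absolute.
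\end{lemma}

\begin{proof}
There are $O(\log T)$ composition and halving stages. Each multiplies the number of wires by $N^{O(1)}$, so there are $2^{O(S)}$ wires at the end. Each takes depth $d$ to depth at most $kd+O(S^2)$, so the final depth is $T^{O(1)}S^2$. Every gate has width at most $q^2$, so its list of bases has size $2^{O(q^2)}$. The first three bounds now follow from Lemma~\ref{lem:graph}.

For the space bound, view each stage as a transducer that reads the current list of machines and writes the next. The bases of a decoder are listed by enumerating subsets of its ground set, and comparing each with $H_{S_u}$ for every polynomial $u$. This takes space $q^{O(1)}$. The remaining work is copying circuits, writing sorting networks, evaluating curves, and numbering wires. In Phase 2, for example, we connect the $i$th request for a type to the $i$th wire of that type. All of this is counting and arithmetic on $O(S)$-bit indices.

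So each stage uses space $S^{O(1)}$ and has output length $2^{O(S)}$. Compose the stages in the standard way, recomputing each intermediate bit when it is needed. The space bounds add over the $O(\log T)$ stages.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $D=\log_2T$ and $m=2D$, so that $\binom mD\ge2^D=T$. Then $q=O(\log T)$ and $\log N=O(\log T\log\log T)$, so $S=O(\log^2T\log\log T)$. Lemma~\ref{lem:size} gives the bounds on $n$, $W$, and space. The number of wires is at least $N^{\log_2T}\ge T^{\log_2T}$, so $\Delta=O(\log^2T)=O(\log n)$.

Since $\log n=\polylog(T)$, composing this reduction with a polylogarithmic-space matching algorithm evaluates the Boolean circuit in space $\polylog(T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:const}]
Let $D$ be a constant and take $m=D\lceil T^{1/D}\rceil$, so that $\binom mD\ge(m/D)^D\ge T$. Now $q$ and $\Delta$ are constants, and $S=O(T^{1/D}\log T)$. The assumed algorithm evaluates the circuit in space $S^{c'}$, where $c'$ depends on $c$ but not on $D$. Since $D$ is arbitrary, circuits can be evaluated in space $O(T^\delta)$ for every $\delta>0$. Every language in $\PP$ reduces to circuit evaluation with $T$ polynomial in the input length, and the theorem follows.
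\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:logW}]
Suppose such an algorithm exists for every $\varepsilon>0$. On the graphs of Theorem~\ref{thm:main} it takes parallel time $T^{O(\varepsilon)}\polylog(T)$. It can therefore be simulated in space $T^{O(\varepsilon)}\polylog(T)$. So circuits can be evaluated in space $O(T^\delta)$ for every $\delta>0$, and we conclude as above.
\end{proof}

\section{Upper Bound for Small Aspect Ratio}\label{sec:ub}

\begin{proof}[Proof of Theorem~\ref{thm:ub}]
Put edge $e$ in bucket $\lfloor\log_2w(e)\rfloor$. There are $O(\log 2W)$ nonempty buckets. Number the edges at each vertex, and color each edge by its pair of numbers at its left and right endpoints. This uses at most $\Delta^2$ colors, and edges of the same color share no endpoint.

Process the buckets from heaviest to lightest, and the colors within a bucket one at a time. In parallel, add every edge of the current bucket and color that keeps the set independent at both of its endpoints. Each such step takes time $\polylog(n)$, using the lists of bases. The result is a matching. A rejected edge $e$ is spanned at one endpoint by chosen edges from its own bucket or heavier ones. These have weight more than $w(e)/2$, so the matching is stable.
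\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rew}]
Let $M^*$ be a greedy matching of $G$. Define $H$ by giving weight $3$ to the edges of $M^*$ and weight $1$ to the others. Let $M$ be stable in $H$. An edge of $M^*\setminus M$ would be spanned at an endpoint by other edges of weight $3$, which is impossible since $M^*$ is a matching. So $M\supseteq M^*$. Since $M^*$ is maximal, $M=M^*$. Hence $H$ is a preserver.

Now suppose a preserver of aspect ratio $2^{\polylog(n)}$ can be found in polylogarithmic space. Apply this to the graph of Theorem~\ref{thm:main}, and run the algorithm of Theorem~\ref{thm:ub} on the result. This finds a stable matching of the original graph in polylogarithmic space, so $\PP\subseteq\polyL$.
\end{proof}

\end{document}
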